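\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}

\title[Sup-Norm Estimates on Convex Domains]{Failure of Sup-Norm Estimates for the $\dbar$ Equation on Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer, in every dimension $n\ge3$, to the question whether the $\dbar$ equation with bounded data has a bounded solution on every bounded convex domain in $\C^n$. Our domain has $C^\infty$ boundary and is strongly convex except at one point, and the data are continuous up to the boundary. We regard a function on the domain as a function of one variable with values in the $H^\infty$ algebras of the slices, and build by induction convex polyhedra for which the resulting one-variable problem has arbitrarily large constants. The same polyhedra give a smooth convex domain on which bounded holomorphic functions cannot always be glued over a cover by two sets, or extended from a hyperplane section.
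\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain, and let $\alpha$ be a $\dbar$-closed $(0,1)$-form on $\Omega$ with bounded coefficients. The \emph{sup-norm problem} asks whether the equation
\begin{equation}\label{e1.1}
\dbar u=\alpha
\end{equation}
has a bounded solution for every such $\alpha$. By the open mapping theorem, it is equivalent to ask for a constant $C=C(\Omega)$ and solutions satisfying
\begin{equation}\label{e1.2}
\|u\|_\infty\le C\|\alpha\|_\infty .
\end{equation}
This estimate is the standard means of passing from local to global constructions in the algebra $H^\infty(\Omega)$ of bounded holomorphic functions.

For $n=1$ the Cauchy transform gives \eqref{e1.2}. Grauert--Lieb \cite{GL} and Henkin \cite{He1} proved it for strongly pseudoconvex domains. Pseudoconvexity alone is not enough: Sibony \cite{Si} constructed a smoothly bounded pseudoconvex counterexample in $\C^3$, and Berndtsson \cite{Be} later found one in $\C^2$.

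On a convex domain, the supporting hyperplanes provide explicit integral formulas, and there are many positive results. Diederich--Fischer--Forn{\ae}ss \cite{DFF} and Cumenge \cite{Cu} proved H\"older estimates, and hence \eqref{e1.2}, for smooth convex domains of finite type. For smooth convex domains in $\C^2$, Polking \cite{Po} obtained $L^p$ estimates with $1<p<\infty$, and Range \cite{Ra} obtained H\"older and BMO estimates. Forn{\ae}ss--Lee--Zhang \cite{FLZ} and Khanh \cite{Kh} proved \eqref{e1.2} for certain convex domains of infinite type in $\C^2$.

Whether \eqref{e1.2} holds on all bounded convex domains, with or without smoothness of the boundary, has remained open. To our knowledge no convex counterexample was known in any dimension. We construct one for each $n\ge3$.

\section{Main Results}

Brudnyi and Withanachchi \cite{BW} glue local solutions of the B\'ezout equation on the polydisk by treating a function of several variables as a function of one of them, with values in the Banach algebra $H^\infty$ of the others. They then apply the one-variable theory of \cite{Br}, which rests on bounded solutions of Banach-valued $\dbar$ equations.

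We apply this slicing to a convex domain $\Omega$. Let $t$ be the first coordinate and $\Omega_t$ the slice over $t$. A smooth form $\alpha=a\,d\bar t$ is closed exactly when $a$ is holomorphic on each slice. For such forms the sup-norm problem is the one-variable problem
\[
\partial u/\partial\bar t=a,\qquad a(t,\cdot),\ u(t,\cdot)\in H^\infty(\Omega_t).
\]
In contrast with the polydisk, the target algebra now moves with $t$. Our first result shows that convexity gives no uniform control of this motion. We write $\D$ for the unit disk and $(t,y,w)$ for the coordinates in $\C^3$.

\begin{theorem}\label{te2.1}
For every $M>0$ there exist a function $\varphi\ge0$ on $\C^2$ which is the maximum of finitely many real affine functions, a number $R>0$, and a function
\[
g(t,y,w)=\sum_{\nu=1}^d g_\nu(t,y)\,e^{-\nu w}
\]
with entire coefficients $g_\nu$, such that the convex sets
\[
T=\{\re w>\varphi(t,y)\},\qquad
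E=\bigl\{|t|<1,\ |y|<1,\ |w|<R,\ \re w>\varphi(t,y)+1/R\bigr\}
\]
have the following properties:
\begin{itemize}
\item[(i)] $|g|\le2$ on $\overline T\cap\{|t|\le 1/3\}$;
\item[(ii)] every holomorphic function $G$ on $E$ which equals $g$ on $E\cap\{t=0\}$ satisfies $\sup_E|G|>M$;
\item[(iii)] $\varphi$ is affine in a neighborhood of $\overline\D\times\{y_*\}$ for some $y_*\in\D$.
\end{itemize}
\end{theorem}

Placing small copies of these polyhedra in the boundary of a single domain, we obtain the solution of the sup-norm problem.

\begin{theorem}\label{te2.2}
Let $n\ge3$. There exist a bounded convex domain $\Omega\subset\C^n$ with $C^\infty$ boundary, a point $P\in\partial\Omega$, and a $\dbar$-closed form $\alpha=a\,d\bar t$ such that:
\begin{itemize}
\item[(i)] $\Omega$ is strongly convex at every point of $\partial\Omega\setminus\{P\}$;
\item[(ii)] $a\in C(\overline\Omega)\cap C^\infty(\overline\Omega\setminus\{P\})$;
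\item[(iii)] for every neighborhood $O$ of $P$, the equation $\dbar u=\alpha$ has no bounded solution on $\Omega\cap O$.
\end{itemize}
\end{theorem}

Next we consider the gluing problem itself. Bounded holomorphic functions extend boundedly from transversal submanifolds of strongly pseudoconvex domains \cite{He2}, and from affine sections of smooth convex domains of finite type \cite{DM}. On a general convex domain, extension can fail even when it is possible near the section.

\begin{theorem}\label{te2.3}
Let $n\ge3$. There exists a bounded convex domain $\Omega\subset\C^n$ with $C^\infty$ boundary such that, with
\[
\Omega'=\Omega\cap\{|t|<1/3\},\qquad \Omega''=\Omega\cap\{|t|>1/4\},
\]
some $f\in H^\infty(\Omega')$ has the following properties:
\begin{itemize}
\item[(i)] no function in $H^\infty(\Omega)$ equals $f$ on $\Omega\cap\{t=0\}$;
\item[(ii)] the function $f/t\in H^\infty(\Omega'\cap\Omega'')$ is not of the form $u'-u''$ with $u'\in H^\infty(\Omega')$ and $u''\in H^\infty(\Omega'')$.
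\end{itemize}
\end{theorem}

\begin{remark}\label{rem2.4}
(a) The exceptional set in Theorem~\ref{te2.2} is as small as possible, by \cite{GL,He1}.

(b) The construction needs two variables in each slice. It does not decide the sup-norm problem for convex domains in $\C^2$.

(c) Besides the slicing of \cite{BW}, we borrow three known devices. We work with Taylor coefficients on a Hartogs domain, in the spirit of \cite{Si,Be}. Our densities are Riesz products. Finally, we add high-frequency terms damped by a factor $1-\|f\|^2$, much as in the constructions of inner functions in the ball (see \cite{Ru}). The proofs below are self-contained apart from textbook facts.
\end{remark}

\section{Proof of Theorem~\ref{te2.1}}

The plan is as follows. We average functions over affine disks which lie in the faces of $T$ and project onto the disk $|t|<1$. For a function bounded by $M$, the average has all its Taylor coefficients bounded by $M$. By repeatedly subdividing the faces, we arrange that the coefficient of $t^L$ depends, up to a small error, only on the restriction of the function to $t=0$, and that it is of order $2^L$ for $g$.

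Fix an integer $L$ with
\begin{equation}\label{e3.1}
2^L\ge12(10M+8),
\end{equation}
and an integer $N>L$, to be chosen at the end. Let $\Gamma$ be the group of $N$th roots of unity, and put
\[
\Phi(\xi)=\max_{a\in\Gamma}\re(\bar a\xi),\qquad p_a(t)=\exp(-1+\bar at/N).
\]
Then $|\xi|/2\le\Phi(\xi)\le|\xi|$. For real $x$, the power $p_a^x$ means $\exp(x(-1+\bar at/N))$. We write $[f]_k$ for the $k$th Taylor coefficient of $f(t)$ at $0$, and $\sigma$ for normalized Lebesgue measure on $[0,2\pi]$. For a trigonometric polynomial $\rho$ we set $\rho^{(\nu)}=\int e^{i\nu\theta}\rho\,d\sigma$. Until the last step we use the variable $z=e^{-w}$.

\smallskip

A \emph{configuration} is a finite family $\cC=(y_j,\lambda_j,\rho_j)_j$, where $y_j\in\D$, the $\lambda_j$ are complex affine functions of $(t,y)$, and the $\rho_j$ are nonnegative trigonometric polynomials, such that $\sum_j\int\rho_j\,d\sigma=1$ and
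\begin{equation}\label{e3.2}
\re\lambda_j(t,y_j)>\re\lambda_l(t,y_j)\qquad\text{for } l\ne j,\ |t|\le1.
\end{equation}
In particular, the points $y_j$ are distinct. We associate with $\cC$ the functions and domains
\[
\varphi=\max_j\re\lambda_j,\qquad \zeta_j=ze^{\lambda_j(t,y)},\qquad
H(\tau)=\{|t|<\tau,\ |y|<1,\ |z|<e^{-\varphi(t,y)}\},
\]
where $0<\tau\le1$. A holomorphic function $u$ on $H(\tau)$ has, for each $j$, an expansion
\begin{equation}\label{e3.3}
u=\sum_{\nu\ge0}c_{j,\nu}(t,y)\,\zeta_j^\nu
\end{equation}
with $c_{j,\nu}$ holomorphic on $\{|t|<\tau,\ |y|<1\}$. The finite sum
\[
U[u](t)=\sum_j\sum_{\nu\ge0}\rho_j^{(\nu)}c_{j,\nu}(t,y_j)
=\lim_{x\uparrow1}\sum_j\int u\bigl(t,y_j,xe^{i\theta-\lambda_j(t,y_j)}\bigr)\rho_j(\theta)\,d\sigma(\theta)
\]
is holomorphic for $|t|<\tau$. The second expression is legitimate by \eqref{e3.2}, and shows that $|U[u](t)|$ is at most the supremum of $|u|$ on the slice over $t$.

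For $u$ holomorphic on $H(1/3)$, let $\|u\|_*$ be the supremum of $|u|$ on $H(1/3)\cap\{|t|=1/4\}$. The \emph{defect} of $\cC$ is
\[
\varepsilon(\cC)=\sup\bigl\{\,\bigl|[U[u]]_{L-1}\bigr|\ :\ u\text{ holomorphic on }H(1/3),\ u|_{z=0}=0,\ \|u\|_*\le1\bigr\}.
\]

Given a large integer $m$, put $s=m^{-1/2}$. The \emph{refinement} $\cC_m$ of $\cC$ is the family, indexed by pairs $(j,a)$ with $a\in\Gamma$, given by
\begin{equation}\label{e3.4}
\begin{gathered}
y_{j,a}=y_j+sa,\qquad
\lambda_{j,a}=\lambda_j+\frac{\bar a}{m}\Bigl(\frac{y-y_j}{s}-\frac tN\Bigr),\\
\rho_{j,a}(\theta)=\frac1N\,\rho_j(\theta)\bigl(1+\re(a^Le^{-im\theta})\bigr).
\end{gathered}
\end{equation}
Objects associated with $\cC_m$ carry the subscript $m$. Thus
\begin{equation}\label{e3.5}
\varphi_m=\max_j\Bigl(\re\lambda_j+\frac{\Phi_j}{m}\Bigr),\qquad\text{where }\ \Phi_j(t,y)=\Phi\Bigl(\frac{y-y_j}{s}-\frac tN\Bigr).
\end{equation}
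In the next three lemmas $\cC$, $L$ and $N$ are fixed, and $m\to\infty$.

\begin{lemma}\label{lem3.1}
We have $\varphi_m\ge\varphi$, and $\varphi_m\to\varphi$ uniformly on bounded sets. For large $m$, the family $\cC_m$ is a configuration, and
\begin{equation}\label{e3.6}\varphi_m=\re\lambda_j+\Phi_j/m\qquad\text{for } |t|\le1,\ |y-y_j|\le2s.
\end{equation}
\end{lemma}

\begin{proof}
On bounded sets $0\le\Phi_j/m=O(m^{-1/2})$, which gives the first assertion. Together with \eqref{e3.2}, this shows that for large $m$, on the set in \eqref{e3.6}, the $j$th term in \eqref{e3.5} is strictly larger than all the others. If $a'\ne a$ and $|t|\le1$, then $|a-a'|\ge4/N$, so
\[
m\re(\lambda_{j,a}-\lambda_{j,a'})(t,y_{j,a})=\re\bigl((\bar a-\bar a')(a-t/N)\bigr)\ge\frac{|a-a'|^2}{2}-\frac{|a-a'|}{N}>0.
\]
Hence \eqref{e3.2} holds for $\cC_m$. Finally, $\sum_a a^L=0$ because $0<L<N$, and therefore $\sum_a\rho_{j,a}=\rho_j$.
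\end{proof}

\begin{lemma}\label{lem3.2}
For large $m$,
\[
\varepsilon(\cC_m)\le\varepsilon(\cC)+3\cdot8^L2^{-N}.
\]
\end{lemma}

\begin{proof}
Let $u$ be holomorphic on $H_m(1/3)$, with $u|_{z=0}=0$ and $\|u\|_*\le1$. Expand it as in \eqref{e3.3}, using the \emph{old} functions $\lambda_j$. By Cauchy's estimates,
\begin{equation}\label{e3.7}
|c_{j,\nu}(t,y)|\le e^{\nu(\varphi_m-\re\lambda_j)(t,y)}\qquad\text{for } |t|=1/4,\ |y|<1.
\end{equation}
All terms $o(1)$ below are uniform in $u$ and in $t$ on the circle $|t|=1/4$. By Cauchy's formula they contribute $o(1)$ to $[U_m[u]]_{L-1}$.

Let $d$ bound the degrees of the $\rho_j$, and let $m>2d$. For $\nu\ge0$,
\[
\rho_{j,a}^{(\nu)}=\frac1N\rho_j^{(\nu)}+\frac{a^L}{2N}\rho_j^{(\nu-m)}.
\]
At $y=y_{j,a}$ we have $e^{\lambda_j-\lambda_{j,a}}=p_a^{1/m}$. Consequently $U_m[u]=S_1+S_2$, where
\begin{align*}
S_1&=\frac1N\sum_{j,a}\sum_{\nu=0}^d\rho_j^{(\nu)}c_{j,\nu}(t,y_j+sa)\,p_a^{\nu/m},\\
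S_2&=\frac1{2N}\sum_{j,a}a^L\sum_{|\nu|\le d}\rho_j^{(\nu)}c_{j,m+\nu}(t,y_j+sa)\,p_a^{1+\nu/m}.
\end{align*}

We begin with $S_1$. Let $\kappa_m$ be the maximum of $\varphi_m-\varphi$ on $\overline\D\times\overline\D$, so that $\kappa_m\to0$. The function $\tilde u(t,y,z)=u(t,y,e^{-\kappa_m}z)$ is one of those occurring in the definition of $\varepsilon(\cC)$. For $\nu\le d$, the bounds \eqref{e3.7} are uniform in $m$. Hence $c_{j,\nu}(t,y_j+sa)=c_{j,\nu}(t,y_j)+o(1)$, and $S_1=U[\tilde u]+o(1)$. Therefore
\begin{equation}\label{e3.8}
|[S_1]_{L-1}|\le\varepsilon(\cC)+o(1).
\end{equation}

To estimate $S_2$, consider
\[
F(t,\eta)=\sum_j\sum_{|\nu|\le d}\rho_j^{(\nu)}c_{j,m+\nu}(t,y_j+s\eta).
\]
For large $m$ this function is holomorphic near $\{|t|\le1/4,\ |\eta|\le2\}$. Let $|t|=1/4$ and $|\eta|\le2$, and put $x=\Phi(\eta-t/N)\in[0,3]$. By \eqref{e3.6}, over the point $(t,y_j+s\eta)$ the function $u$ is bounded by $1$ on the disk $|\zeta_j|<e^{-x/m}$. In particular, $|c_{j,m+\nu}(t,y_j+s\eta)|\le e^6$ for $|\nu|\le d$. Integrating $u$ against $\rho_j(\theta)e^{-im\theta}$ on circles in this disk, and letting the radius tend to $e^{-x/m}$, we get
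\[
\Bigl|\sum_{|\nu|\le d}\rho_j^{(\nu)}c_{j,m+\nu}(t,y_j+s\eta)\,e^{-x(1+\nu/m)}\Bigr|\le\int\rho_j\,d\sigma.
\]
Since $e^{-x\nu/m}\to1$ and $p_a^{\nu/m}\to1$ uniformly, it follows that
\begin{equation}\label{e3.9}
|F(t,\eta)|\le e^3+o(1)\qquad\text{for } |t|=1/4,\ |\eta|\le2,
\end{equation}
and that
\[
S_2=\frac1{2N}\sum_a a^Lp_a(t)F(t,a)+o(1)=\frac1{2e}\sum_{k\ge0}\frac{(t/N)^k}{k!}A_k(t)+o(1),
\]
where $A_k(t)=N^{-1}\sum_a a^{L-k}F(t,a)$.

Each $A_k$ is holomorphic for $|t|\le1/4$, so the terms with $k\ge L$ do not contribute to the coefficient of $t^{L-1}$. For $k<L$, the function $A_k$ is the sum of those Taylor coefficients of $F(t,\cdot)$ whose index is congruent to $k-L$ modulo $N$. All these indices are at least $N-L$. By \eqref{e3.9},
\[
|A_k(t)|\le2^{L-N+1}(e^3+o(1))\qquad\text{for } |t|=1/4.
\]
Thus
\[
|[S_2]_{L-1}|\le4^{L-1}\,\frac{e^{1/(4N)}}{2e}\,2^{L-N+1}e^3+o(1)\le\frac52\cdot8^L2^{-N}+o(1).
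\]
Combining this with \eqref{e3.8} proves the lemma.
\end{proof}

We now construct $g$ along with the configurations. Let $\mathcal K$ be the Hardy space of the disk $|t|<1/2$, with norm $\|f\|^2=\sum_k4^{-k}|[f]_k|^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e3.10}
|f(t)|\le\tfrac{3}{\sqrt5}\|f\|\qquad\text{for } |t|\le1/3.
\end{equation}
We have $\|p_a\|\le1$, and $q(t)=(2t)^L$ is a unit vector. Put
\[
b=\frac1{2N}\sum_aa^Lp_a=\frac1{2e}\sum_{\substack{k\ge0\\ k\equiv L\ (\mathrm{mod}\ N)}}\frac{(t/N)^k}{k!},
\qquad
\beta=\langle b,q\rangle=\frac{1}{2e\,L!\,(2N)^{L}}.
\]
Then $0<\beta<1/10$ and $\|b\|\le2\beta$.

Let $g$ be a polynomial in $z$ without constant term, whose coefficients are entire functions of $(t,y)$. Its \emph{traces} are the elements $f_j(\theta)\in\mathcal K$ defined by
\[
f_j(\theta)(t)=g\bigl(t,y_j,e^{i\theta-\lambda_j(t,y_j)}\bigr).
\]
We call $g$ \emph{admissible} for $\cC$ if
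\begin{itemize}
\item[(a)] $\sup\{|g(t,y,z)|:\ |t|\le1/3,\ y\in\C,\ |z|\le e^{-\varphi(t,y)}\}<2$;
\item[(b)] $\|f_j(\theta)\|<1$ for all $j$ and $\theta$.
\end{itemize}
For such $g$ we set
\[
X=\sum_j\int\re\langle f_j,q\rangle\rho_j\,d\sigma=2^{-L}\re\,[U[g]]_L,
\qquad
V=\sum_j\int\|f_j\|^2\rho_j\,d\sigma.
\]
Each $f_j$ is a $\mathcal K$-valued trigonometric polynomial. Hence there is a Laurent polynomial $\chi_j$ with $\chi_j(e^{i\theta})=1-\|f_j(\theta)\|^2$. Define
\[
g^{(m)}=g+\beta\sum_j\zeta_j^m\chi_j(\zeta_j).
\]
For large $m$, this is again a polynomial in $z$ with entire coefficients and no constant term.

\begin{lemma}\label{lem3.3}
Let $g$ be admissible for $\cC$. Then $g^{(m)}$ is admissible for $\cC_m$ when $m$ is large, and the corresponding quantities $X_m$, $V_m$ satisfy
\[
\lim_{m\to\infty}X_m=X+\beta^2(1-V),\qquad
\limsup_{m\to\infty}V_m\le V+5\beta^2(1-V).
\]
\end{lemma}

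\begin{proof}
If $|z|\le e^{-\varphi_m(t,y)}$, then \eqref{e3.5} gives, for large $m$ and a constant $A$ independent of $m$,
\begin{equation}\label{e3.11}
|\zeta_j|^m\le e^{-\Phi_j}\le1,\qquad |\zeta_j^m\chi_j(\zeta_j)|\le A|\zeta_j|^{m/2}.
\end{equation}

Suppose that (a) fails for infinitely many $m$. Along these $m$, choose points with $|t|\le1/3$ and $|z|\le e^{-\varphi_m}$ at which $\liminf|g^{(m)}|\ge2$. If $|\zeta_j|^m\to0$ at these points for every $j$, then $g^{(m)}-g\to0$ there. Since $\varphi_m\ge\varphi$, this contradicts (a) for $g$.

Otherwise, along a subsequence, $|\zeta_j|^m\ge c>0$ for some fixed $j$. Then $\Phi_j$ stays bounded, so $y\to y_j$. For $l\ne j$ we have $\Phi_l\to\infty$, and the $l$th term of the sum tends to $0$ by \eqref{e3.11}. Also $|\zeta_j|\to1$, so we may assume that $\zeta_j\to e^{i\theta}$ and $t\to t_0$. Then $g\to f_j(\theta)(t_0)$. By (b) and \eqref{e3.10},
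\[
\limsup|g^{(m)}|\le3/\sqrt5+\beta<2,
\]
which is again a contradiction. This proves (a) for $g^{(m)}$.

At the point $y=y_{j,a}$, $z=e^{i\theta-\lambda_{j,a}(t,y_{j,a})}$, with $|t|\le1/2$, we have $|z|=e^{-\varphi_m}$ and $\zeta_j=e^{i\theta}p_a^{1/m}$. The terms with $l\ne j$ tend to $0$ by \eqref{e3.11}. Hence the new traces satisfy
\begin{equation}\label{e3.12}
f_{j,a}(\theta)=f_j(\theta)+\beta\chi_j(e^{i\theta})\,e^{im\theta}p_a+o(1)
\end{equation}
in $\mathcal K$, uniformly in $\theta$. As $x+\beta(1-x^2)<1$ for $0\le x<1$, compactness of the circle gives (b) for large $m$.

Finally, if $\Psi$ is continuous and $2\pi$-periodic in both variables, then
\[
\int\Psi(\theta,m\theta)\,d\sigma(\theta)\longrightarrow\iint\Psi(\theta,\psi)\,d\sigma(\theta)\,d\sigma(\psi).
\]
So in computing the limits of $X_m$ and $V_m$ from \eqref{e3.4} and \eqref{e3.12}, we may replace $m\theta$ by a new variable $\psi$. The pair $(a,\psi)$ is then independent of $(j,\theta)$ and has probability density $N^{-1}(1+\re(a^Le^{-i\psi}))$. For this density, the mean of $e^{i\psi}p_a$ is $b$. Writing $\chi_j$ for $\chi_j(e^{i\theta})\in(0,1]$, we obtain
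\begin{align*}
\lim X_m&=X+\beta\langle b,q\rangle\sum_j\int\chi_j\rho_j\,d\sigma,\\
\limsup V_m&\le V+\sum_j\int\bigl(2\beta\|b\|\,\|f_j\|\chi_j+\beta^2\chi_j^2\bigr)\rho_j\,d\sigma.
\end{align*}
It remains to use $\|b\|\le2\beta$ and $\sum_j\int\chi_j\rho_j\,d\sigma=1-V$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{te2.1}]
For fixed $L$, the number $\beta^{-2}$ grows polynomially in $N$. Choose $N$ so large that
\begin{equation}\label{e3.13}
3\cdot8^L2^{-N}\beta^{-2}\le1.
\end{equation}
Start with the configuration consisting of the single triple $(0,0,1)$, and with $g=0$. Then $\varphi=0$, the defect is $0$, and $X=V=0$.

Suppose that at some stage $V\le6X$ and $X\le1/12$. Then $V\le1/2$. By Lemmas~\ref{lem3.1}--\ref{lem3.3}, for a sufficiently large $m$ the function $g^{(m)}$ is admissible for $\cC_m$, and
\[
X_m\ge X+\beta^2/3,\qquad V_m\le6X_m,\qquad \varepsilon(\cC_m)\le\varepsilon(\cC)+3\cdot8^L2^{-N}.
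\]
After at most $\beta^{-2}$ such steps we reach $X>1/12$. In view of \eqref{e3.13}, we then have a configuration $\cC$ with $\varphi\ge0$ and an admissible function $g$ such that
\begin{equation}\label{e3.14}
\varepsilon(\cC)\le1,\qquad |[U[g]]_L|>2^L/12.
\end{equation}
With $z=e^{-w}$, assertion (i) follows from (a), and (iii) follows from \eqref{e3.2}.

Suppose that (ii) fails for every $R$. By Montel's theorem there is a holomorphic function $G$ on $T\cap\{|t|<1,\ |y|<1\}$ with $|G|\le M$ and $G=g$ for $t=0$. The averages
\[
\frac1K\sum_{k=1}^KG(t,y,w+2\pi ik)
\]
have the same properties. Passing to a limit point as $K\to\infty$, we may assume that $G$ is $2\pi i$-periodic in $w$. It is then a bounded holomorphic function of $(t,y,z)$ on $H(1)\setminus\{z=0\}$, and so extends to $H(1)$.

Put $G_0=G-G|_{z=0}$. Then $|G_0|\le2M$, the function $G_0$ vanishes for $z=0$, and $G_0=g$ for $t=0$. Therefore $u=(G_0-g)/t$ is holomorphic on $H(1/3)$, vanishes for $z=0$, and satisfies $\|u\|_*\le8M+8$. We have
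\[
U[g]=U[G_0]-t\,U[u],
\]
and $U[G_0]$ is holomorphic and bounded by $2M$ on $\D$. By \eqref{e3.14},
\[
2^L/12<|[U[G_0]]_L|+|[U[u]]_{L-1}|\le10M+8.
\]
This contradicts \eqref{e3.1}, and the theorem is proved.
\end{proof}

\section{Proof of Theorem~\ref{te2.2}}

We write points of $\C^n$ as $Z=(t,y,w,v)$, with $v\in\C^{n-3}$. The letter $W$ always denotes a function of the form $w-\lambda(t,y)$, with $\lambda$ complex affine.

We first describe how to insert a polyhedron into a flat piece of boundary. Let $r$ be a smooth convex function on $\C^n$ which equals $-\re W$ on an open set $O$. Let $t'=(t-t_0)/s$ and $y'=(y-y_0)/s'$, where $s,s'>0$, and assume that
\begin{equation}\label{e4.1}
\{|t'|\le1,\ |y'|\le1,\ W=0,\ v=0\}\subset O.
\end{equation}
Given $M$, take $\varphi$, $R$, $g$, $T$, $E$ from Theorem~\ref{te2.1}. Let $\tilde\varphi$ be the convolution of $\varphi$ with a smooth radial probability density of small support. Then $\tilde\varphi$ is smooth and convex, and we may assume that
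\[
\varphi\le\tilde\varphi\le\varphi+1/(2R).
\]
If $\varphi$ is affine near a given compact set, we may also assume that $\tilde\varphi=\varphi$ near that set. For $\delta>0$ put
\[
w'=W/\delta,\qquad \tilde r=r+\delta\tilde\varphi(t',y'),\qquad E'=\{Z:\ (t',y',w')\in E,\ v=0\}.
\]
The function $\tilde r\ge r$ is smooth and convex. As $\delta\to0$, it tends to $r$ with all derivatives on compact sets.

\begin{lemma}\label{lem4.1}
If $\tilde r(Z)\le0$, then $(t',y',w')\in\overline T$. If $\delta$ is small, then $E'\subset O$ and $\tilde r\le-\delta/(2R)$ on $E'$.
\end{lemma}

\begin{proof}
By convexity, $r\ge-\re W$ everywhere. Thus $\tilde r\ge\delta(\tilde\varphi(t',y')-\re w')$, with equality on $O$. This gives the first assertion. The second follows from \eqref{e4.1}, since $|W|<\delta R$ and $\re w'>\tilde\varphi+1/(2R)$ on $E'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te2.2}]
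Fix a smooth convex function $h$ on $\mathbb R$ with $h=0$ on $(-\infty,1]$ and $h'>0$ on $(1,\infty)$. For an open ball $B$ with center $Z_B$ and radius $\varrho$, put
\[
\gamma_B(Z)=h(|Z-Z_B|^2/\varrho^2).
\]
This convex function vanishes exactly on $\overline B$, and its real Hessian is positive definite off $\overline B$. Also fix a smooth function $\chi:\C\to[0,1]$ which equals $1$ for $|t|\le1/4$ and has support in $\{|t|<1/3\}$.

We construct smooth convex functions $r_0\le r_1\le\cdots$, functions $W_k$, and open balls $B_k$ with centers $P_k=(t_k,y_k,w_k,0)$, such that
\begin{equation}\label{e4.2}
W_k(P_k)=0,\qquad r_k=-\re W_k\ \text{ on }B_k,\qquad r_k>-\re W_k\ \text{ off }\overline B_k.
\end{equation}
Let $B_0$ be the unit ball, $W_0=w$, and $r_0=-\re w+\gamma_{B_0}$. The set $\{r_0\le0\}$ is compact. Fix an open ball $Q$ containing it.

Suppose that $r_k$, $W_k$ and $B_k$ are given. Put $t'=(t-t_k)/s_k$ and $y'=(y-y_k)/s_k$, with $s_k>0$ so small that
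\begin{equation}\label{e4.3}
\{|t'|\le2,\ |y'|\le1,\ W_k=0,\ v=0\}\subset B_k.
\end{equation}
Perform the insertion with
\[
r=r_k,\qquad O=B_k,\qquad M=2+(k+1)^2/s_k.
\]
Denote the resulting $R$, $\delta$, $E'$ by $R_k$, $\delta_k$, $E_k$.

The function $\varphi$ is affine near some point $(t^*,y^*)$ with $1<|t^*|<2$ and $|y^*|<1$. We arrange that $\tilde\varphi=\varphi=\re\lambda^*$ near this point, with $\lambda^*$ complex affine. Put
\[
W_{k+1}=W_k-\delta_k\lambda^*(t',y'),
\]
and let $P_{k+1}$ be the point where $(t',y')=(t^*,y^*)$, $W_{k+1}=0$ and $v=0$. For small $\delta_k$ this point lies in $B_k$, and $\tilde r=-\re W_{k+1}$ near it.

Choose a ball $B_{k+1}$ centered at $P_{k+1}$ on which this equality holds. We take its radius less than half that of $B_k$, and so small that
\begin{equation}\label{e4.4}
\overline B_{k+1}\subset B_k\cap\{|t'|>1\}.
\end{equation}
For a small $\epsilon_k>0$, set $r_{k+1}=\tilde r+\epsilon_k\gamma_{B_{k+1}}$. Since $\tilde r\ge-\re W_{k+1}$ by convexity, \eqref{e4.2} holds for $k+1$. We also define the smooth $\dbar$-closed form
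\begin{equation}\label{e4.5}
\alpha_k=\frac1{k+1}\,\frac{\partial\chi}{\partial\bar t}(t')\,\frac{g(t',y',w')}{t'}\,d\bar t
\end{equation}
on $\C^n$.

We choose $\delta_k$, and then $\epsilon_k$, so small that the conclusions of Lemma~\ref{lem4.1} and the following three conditions hold:
\begin{itemize}
\item[(1)] the derivatives of $r_{k+1}-r_k$ of orders $0,\dots,k$ are at most $2^{-k}$ on $\overline Q$;
\item[(2)] $r_{k+1}<-\delta_l/(4R_l)$ on $\overline E_l$ for all $l\le k$;
\item[(3)] the derivatives of $\alpha_k$ of orders $0,\dots,k$ are at most $2^{-k}$ on the compact set $\{r_k\le0\}\setminus2B_k$, where $2B_k$ is the concentric ball of twice the radius.
\end{itemize}
Condition (2) can be met by induction for $l<k$, and by Lemma~\ref{lem4.1} for $l=k$. To meet (3), note that by \eqref{e4.2} the function $\re W_k$ has a positive lower bound on the compact set in question. The form $\alpha_k$ is a finite sum of terms $e^{-\nu W_k/\delta_k}$, with $\nu\ge1$, multiplied by smooth forms independent of $\delta_k$. So all its derivatives tend to zero on that set as $\delta_k\to0$.

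By (1), the functions $r_k$ converge on $Q$ to a smooth convex function $r\ge r_0$. Put
\[
\Omega=\{Z\in Q:\ r(Z)<0\}.
\]
This convex domain is relatively compact in $Q$ and contains every $E_k$, by (2). A convex function which takes a negative value has no critical point on its zero set. Hence $\partial\Omega$ is smooth.

The balls $\overline B_k$ decrease to a point $P$, and $r(P)=\lim r_k(P_k)=0$. Every $Z\ne P$ lies outside some $\overline B_{k+1}$, and $r-\epsilon_k\gamma_{B_{k+1}}$ is convex. Thus the Hessian of $r$ is positive definite at $Z$, which proves (i).

By \eqref{e4.3} and \eqref{e4.4}, the disks $D_k=\{|t-t_k|<s_k\}$ are pairwise disjoint. Both $E_k$ and the support of $\alpha_k$ lie over $D_k$. By Lemma~\ref{lem4.1} and Theorem~\ref{te2.1}(i), we have $|\alpha_k|\le C/(k+1)$ on $\overline\Omega$, where $C$ depends only on $\chi$. Therefore
\[
\alpha=\sum_{k\ge0}\alpha_k
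\]
converges uniformly on $\overline\Omega$. By (3), it converges with all derivatives on compact subsets of $\overline\Omega\setminus\{P\}$. So $\alpha$ is $\dbar$-closed, and (ii) holds.

Finally, let $\dbar u=\alpha$ on $\Omega\cap O$, where $O$ is a neighborhood of $P$. By elliptic regularity, $u$ is smooth in the interior of this set. For large $k$ this interior contains $E_k$, and $\alpha=\alpha_k$ on $E_k$. In the coordinates $(t',y',w')$ of the $k$th step, consider the function
\[
G=\chi(t')\,g-\frac{k+1}{s_k}\,t'u
\]
on $E$. It is holomorphic by \eqref{e4.5}, and it equals $g$ for $t'=0$. By Theorem~\ref{te2.1},
\[
2+\frac{(k+1)^2}{s_k}<\sup_E|G|\le2+\frac{k+1}{s_k}\sup_{E_k}|u|.
\]
Thus $\sup_{E_k}|u|>k+1$ for all large $k$. This proves (iii).
\end{proof}

\section{Proof of Theorem~\ref{te2.3}}

\begin{proof}
This time we insert all the polyhedra over the same disk $|t|<1$. We construct smooth convex functions $r_k$ such that $r_k=-\re W_k$ on a neighborhood $O_k$ of a disk
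\[
\Delta_k=\{|t|\le1,\ y=y_k,\ W_k=0,\ v=0\}.
\]
Start with $y_0=0$, $W_0=w$ and $r_0=-\re w+\gamma_B$, where $B$ is the ball of radius $2$ about the origin. Let $Q$ be an open ball containing $\{r_0\le0\}$.

At the $k$th step, put $t'=t$ and $y'=(y-y_k)/s'$, with $s'$ so small that \eqref{e4.1} holds for $O_k$ and $W_k$. Perform the insertion with $r=r_k$ and $M=k+1$. By Theorem~\ref{te2.1}(iii), we may arrange that $\tilde\varphi=\varphi=\re\lambda^*$ near $\overline\D\times\{y_*\}$, with $\lambda^*$ complex affine. Set
\[
r_{k+1}=\tilde r,\qquad W_{k+1}=W_k-\delta_k\lambda^*(t,y'),\qquad y_{k+1}=y_k+s'y_*.
\]
For small $\delta_k$ we have $\Delta_{k+1}\subset O_k$, and $r_{k+1}=-\re W_{k+1}$ near $\Delta_{k+1}$. We also take $\delta_k$ so small that conditions (1) and (2) of the preceding proof hold. As there, $r=\lim r_k$ defines a bounded convex domain $\Omega$ with smooth boundary which contains every $E_k$.

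Let $f_k=g(t,y',w')$ be the entire function given by the $k$th step. By Lemma~\ref{lem4.1} and Theorem~\ref{te2.1}, we have $|f_k|\le2$ on $\Omega'$, while every $G\in H^\infty(\Omega)$ which equals $f_k$ for $t=0$ satisfies $\|G\|_\infty>k$. Consider the Banach space
\[
Y=\bigl\{(f,G)\in H^\infty(\Omega')\oplus H^\infty(\Omega):\ f=G\ \text{on }\Omega\cap\{t=0\}\bigr\}.
\]
If the projection of $Y$ to $H^\infty(\Omega')$ were onto, the open mapping theorem would give extensions of the $f_k$ with uniformly bounded norms. Hence some $f\in H^\infty(\Omega')$ lies outside its range. This proves (i).

Suppose that $f/t=u'-u''$ on $\Omega'\cap\Omega''$, with $u'\in H^\infty(\Omega')$ and $u''\in H^\infty(\Omega'')$. Then the functions $f-tu'$ on $\Omega'$ and $-tu''$ on $\Omega''$ agree on the intersection. Together they define an element of $H^\infty(\Omega)$ which equals $f$ for $t=0$. This contradicts (i), and proves (ii).
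\end{proof}

\end{document}
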